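\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{C})}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title[Bowditch representations of free groups of any rank]{Bowditch representations of free groups of any rank: characterizations, thresholds and dynamics of $\Out(\F_n)$}
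\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a representation of the free group $\F_n$, $n\geq 2$, into the isometry group of a geodesic $\delta$-hyperbolic space is primitive-stable if and only if the lengths of its primitive elements grow linearly. This holds if and only if it is convex-cocompact on every proper free factor and has finitely many primitive classes below any given length. These equivalences were known in rank two. In that case we show that finiteness below a single threshold $K>12\delta$ suffices, which improves Schlich's constant $329\delta$ and removes the visibility assumption. For $n\geq 3$ we show that no threshold depending only on $n$ and $\delta$ exists. As an application, no domain of discontinuity of $\Out(\F_n)$ in the $\PSL$-character variety contains the class of a representation on the boundary of the primitive-stable set.
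\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\F_n$ be the free group of rank $n\geq 2$, with a fixed basis, and let $\X$ be a geodesic Gromov-hyperbolic space with a basepoint $o$. The group $\Out(\F_n)$ acts on the conjugacy classes of representations $\rho:\F_n\to\Isom(\X)$, and one would like to know where this action is properly discontinuous. The classical example of such a domain consists of the \emph{convex-cocompact} representations, those for which $g\mapsto\rho(g)o$ is a quasi-isometric embedding. Larger domains are obtained by looking only at \emph{primitive} elements, that is, members of bases of $\F_n$.

We write $\PP(\F_n)$ for the set of primitive elements modulo conjugation and inversion, $|g|$ for the word length of $g$, and $\Vert g\Vert$ for its cyclically reduced length. The \emph{stable norm} of an isometry $A$ is $l_S(A)=\lim_k d(o,A^ko)/k$. It is positive exactly when $A$ is hyperbolic. We put $l_\rho(g)=l_S(\rho(g))$.

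\begin{Definition}[Minsky \cite{Min}]
A representation $\rho$ is \emph{primitive-stable} if there is $C\geq1$ such that
\begin{equation}\label{eq:PS}
d(\rho(g)o,\rho(h)o)\geq \tfrac1C|g^{-1}h|-C
\end{equation}
whenever $g$ and $h$ lie on the axis of the same primitive element in the Cayley tree of $\F_n$.
\end{Definition}

An older approach, due to Bowditch \cite{Bow} and Tan-Wong-Zhang \cite{TWZ} for $\F_2$ and $\PSL$, uses only the traces of primitive elements. Their \emph{$BQ$-conditions} were shown to be equivalent to primitive stability by Lee-Xu \cite{LX} and Series \cite{Ser}. Related results for $\F_2$ were obtained by Lawton-Maloni-Palesi \cite{LMP} in $\mathrm{SU}(2,1)$ and by Fl\'echelles \cite{Fle} in real hyperbolic spaces. The most general ones are Schlich's \cite{Sch22,Sch25}. If $\X$ is a $\delta$-hyperbolic visibility space, then a representation of $\F_2$ is primitive-stable if and only if $l_\rho$ grows linearly on $\PP(\F_2)$, and if and only if primitive elements are hyperbolic and only finitely many primitive classes have $l_\rho\leq 329\delta$. See \cite{CMS} for a recent survey.

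All these proofs rely on the Farey description of $\PP(\F_2)$, which is not available in higher rank. The comparison between the $BQ$-conditions and primitive stability for general $n$ is raised as an open question in \cite[\S1.5]{Fle}. To our knowledge it was not known, for any $n\geq3$ and even in $\PSL$, whether linear growth implies primitive stability.

\subsection{Characterizations in any rank}
Our main result is the following. Throughout, $\delta$-hyperbolic means that each side of a geodesic triangle lies within distance $\delta$ of the union of the other two. The labels are chosen to match those of \cite[Theorem 1.1]{Sch25}.

\begin{Theorem}\label{thm:main}
Let $\X$ be a geodesic $\delta$-hyperbolic space, let $n\geq2$ and let $\rho:\F_n\to\Isom(\X)$ be a representation. The following are equivalent.
\begin{itemize}
\item[(BQb)] The restriction of $\rho$ to every proper free factor is convex-cocompact, and for every $K$ the set $\{[w]\in\PP(\F_n) : l_\rho(w)\leq K\}$ is finite.
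\item[(BQd)] There are $C>0$ and $D\geq0$ such that $l_\rho(w)\geq\frac1C\Vert w\Vert-D$ for all $[w]\in\PP(\F_n)$.
\item[(PS)] The representation $\rho$ is primitive-stable.
\end{itemize}
If $n=2$, they are also equivalent to the following condition.
\begin{itemize}
\item[(BQa)] Every primitive element has hyperbolic image, and for some $K>12\delta$ the set $\{[w]\in\PP(\F_2) : l_\rho(w)\leq K\}$ is finite.
\end{itemize}
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item The space $\X$ need not be proper, complete or a visibility space. In (BQb), the quasi-isometry constants may depend arbitrarily on the free factor.
\item For $n=2$, the first half of (BQb) just says that primitive elements are hyperbolic. Theorem \ref{thm:main} therefore contains the equivalence of (BQa), (BQb) and (BQd) in \cite[Theorem 1.1]{Sch25}, as well as \cite[Corollary 1.3]{Sch25}. Neither is used in our proof. Schlich's remaining condition (BQc) concerns a subtree of the Farey tree, and we do not discuss it.
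\item For $n\geq3$, the first half of (BQb) cannot be weakened to the hyperbolicity of primitive elements. Indeed, a Klein combination of a Fuchsian punctured torus group $\langle a,b\rangle$ with a Schottky group of rank $n-2$ gives a geometrically finite subgroup of $\PSL$ whose parabolics are the conjugates of the nontrivial powers of $[a,b]$. Its primitive elements are hyperbolic and it has finitely many closed geodesics below any length, but the free factor $\langle a,b\rangle$ is not convex-cocompact.
\item We do not claim that the constant $12$ is optimal.
\end{enumerate}
\end{Remark}

The restriction of (BQa) to rank two cannot be removed.

\begin{Theorem}\label{thm:nothreshold}
For all $n\geq3$ and $K>0$, there are a proper $\mathrm{CAT}(-1)$ space $\X$ and a representation $\rho:\F_n\to\Isom(\X)$ which is convex-cocompact on every proper free factor, has only finitely many primitive classes with $l_\rho\leq K$, and is not primitive-stable.
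\end{Theorem}

\subsection{Consequences for the dynamics}
In $\PSL$, primitive-stable representations form an open set whose image in the character variety is a domain of discontinuity for $\Out(\F_n)$ \cite{Min}. Because Theorem \ref{thm:main} describes this set by lengths alone, it implies that the domain cannot be enlarged across its boundary.

\begin{Corollary}\label{cor:dyn}
Let $n\geq2$, and let $\rho$ lie on the boundary of the set of primitive-stable representations in $\Hom(\F_n,\PSL)$. Then $\rho$ is a limit of representations that send some primitive element to an elliptic element of finite order. In particular, $[\rho]$ lies in no open invariant set on which $\Out(\F_n)$ acts properly discontinuously.
\end{Corollary}

We do not rule out domains of discontinuity disjoint from the closure of the primitive-stable set.

\subsection{Ingredients of the proof}
We consider equivariant maps from trees to $\X$ and minimize their total length. These are the carrier graphs of White \cite{Whi} and Souto \cite{Sou}. Proposition \ref{prop:dichotomy} is a version of a principle found in \cite{Sou} and in the Nielsen methods of Kapovich-Weidmann \cite{KW}: when the short part of such a graph is undistorted, either the whole graph is undistorted or it can be shortened.

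The new ingredient is a constraint in the minimization, which makes the graph follow a given primitive element $w$, much as one of Thurston's pleated surfaces realizes a given simple curve. We mark one point of the graph, the \emph{gate}, and require that the successive passages of $w$ through it make almost geodesic progress, with constants depending only on $\delta$. Shortening the graph away from the gate preserves this constraint. Other shortenings may destroy it, but it is restored, with the same constants, by moving the gate to the middle of a long edge. Errors therefore do not accumulate.

In rank two we follow Bowditch's argument on the Farey tree, as Schlich does. The better constant comes from sharper forms of \cite[Propositions 4.1, 5.1 and 5.3]{Sch25}, which we derive directly from the four-point inequality. For other matrix-like inequalities obtained from it, see Oreg\'on-Reyes \cite{OR}.

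\subsection{Plan of the paper}
Section \ref{sec:prelim} collects facts on hyperbolic spaces. Section \ref{sec:finite} draws two finiteness properties from (BQb). Section \ref{sec:carriers} studies carriers, and Section \ref{sec:gates} proves the equivalence of (BQb), (BQd) and (PS). Section \ref{sec:two} treats (BQa). Theorem \ref{thm:nothreshold} is proved in Section \ref{sec:example} and Corollary \ref{cor:dyn} in Section \ref{sec:dyn}.

\section{Preliminaries on hyperbolic geometry}\label{sec:prelim}

In Sections \ref{sec:prelim} to \ref{sec:two}, the space $\X$ is geodesic and $\delta$-hyperbolic, and we put $\eta=2\delta$. When a representation $\rho$ is fixed, we write $gx$ for $\rho(g)x$.

\subsection{The four-point inequality}
The Gromov product $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ is $1$-Lipschitz in each variable and satisfies $(x|y)_z+(x|z)_y=d(y,z)$. The next lemma is classical. We prove it because its constant enters the threshold $12\delta$.

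\begin{Lemma}
For all $x,y,z,w\in\X$,
\begin{equation}\label{eq:four}
d(x,y)+d(z,w)\leq\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+4\delta .
\end{equation}
Equivalently,
\begin{equation}\label{eq:gromov}
(x|y)_w\geq\min\{(x|z)_w,(z|y)_w\}-\eta .
\end{equation}
\end{Lemma}

\begin{proof}
By connectedness, some $p\in[x,y]$ is $\delta$-close to both $[x,z]$ and $[y,z]$, and some $q\in[x,y]$ is $\delta$-close to both $[x,w]$ and $[y,w]$. Exchanging $x$ and $y$ if needed, assume that $x,p,q,y$ occur in this order. Then
\begin{align*}
d(y,z)+d(x,w)&\geq d(y,p)+d(p,z)+d(x,q)+d(q,w)-4\delta\\
&=d(x,y)+d(z,p)+d(p,q)+d(q,w)-4\delta\geq d(x,y)+d(z,w)-4\delta.\qedhere
\end{align*}
\end{proof}

\subsection{Aligned sequences}
A finite or infinite sequence $(z_i)$ in $\X$ is \emph{$\lambda$-aligned} if $(z_i|z_k)_{z_j}\leq\lambda$ whenever $i\leq j\leq k$. Deleting or repeating terms preserves this property. The \emph{excess} of a finite sequence $z_0,\dots,z_m$ is $\sum_i d(z_i,z_{i+1})-d(z_0,z_m)$. By the triangle inequality, it does not increase when a term is deleted. By induction, a $\lambda$-aligned sequence with $k+2$ terms has excess at most $2k\lambda$.

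We use the stability of quasi-geodesics \cite[III.H.1.7]{BH} in the following form.

\begin{Lemma}\label{lem:morse}
For every $\lambda\geq1$ there is $\lambda^*$, depending only on $\lambda$ and $\delta$, such that every sequence satisfying $|i-j|/\lambda-\lambda\leq d(z_i,z_j)\leq\lambda|i-j|$ for all $i,j$ is $\lambda^*$-aligned.
\end{Lemma}

The next statement is the usual local-to-global principle, with no condition on the lengths of the first and last steps.

\begin{Lemma}\label{lem:chain}
Suppose that $(z_{i-1}|z_{i+1})_{z_i}\leq c$ for $0<i<m$, and that $d(z_i,z_{i+1})>2c+3\eta$ for $0<i<m-1$. Then $z_0,\dots,z_m$ is $(c+2\eta)$-aligned.
\end{Lemma}

\begin{proof}
We first show by induction on $j$ that $(z_i|z_{j+1})_{z_j}\leq c+\eta$ for $i<j<m$. The case $j=i+1$ holds by assumption. For $j\geq i+2$, the induction hypothesis gives
\[(z_i|z_{j-1})_{z_j}=d(z_{j-1},z_j)-(z_i|z_j)_{z_{j-1}}>c+2\eta .\]
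Since $(z_{j-1}|z_{j+1})_{z_j}\leq c$, the claim follows from \eqref{eq:gromov}. Reading the sequence backwards, the displayed inequality becomes $(z_k|z_{j+1})_{z_j}>c+2\eta$ for $j>0$ and $k\geq j+2$. Together with the claim and \eqref{eq:gromov}, this gives $(z_i|z_k)_{z_j}\leq c+2\eta$.
\end{proof}

\begin{Lemma}\label{lem:insert}
In a $\lambda$-aligned sequence, join each pair of consecutive terms by a finite $\lambda$-aligned sequence, called a block. The resulting sequence is $7\lambda$-aligned.
\end{Lemma}

\begin{proof}
Take three terms $x,y,z$, in this order, and a block containing each. The endpoints of these blocks are at most six terms of the original sequence, so they have excess at most $8\lambda$. Inserting $x,y,z$ in their blocks adds at most $6\lambda$. Hence the excess $2(x|z)_y$ of $x,y,z$ is at most $14\lambda$.
\end{proof}

\section{Finiteness properties of Bowditch representations}\label{sec:finite}

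In this section $\rho$ satisfies (BQb). We first control the points that are moved little by two members of a basis. The Euclidean algorithm in the proof is the one used for irreducibility in \cite[\S3]{Sch25}.

\begin{Lemma}\label{lem:bounded}
Let $a,b$ be distinct members of a basis of $\F_n$. For every $R$, the set of $x\in\X$ with $d(x,ax)\leq R$ and $d(x,bx)\leq R$ is bounded.
\end{Lemma}

\begin{proof}
Suppose that it contains points $x_k$ with $d(o,x_k)\to\infty$. After a diagonal extraction, the limit $q(g)=\lim_k\big(d(go,x_k)-d(o,x_k)\big)$ exists for all $g\in\langle a,b\rangle$. For $g,h\in\langle a,b\rangle$, apply \eqref{eq:four} to the points $o,ho,x_k,g^{-1}x_k$. The sum $d(o,ho)+d(x_k,g^{-1}x_k)$ is bounded. The other two sums tend to infinity, so they eventually differ by at most $4\delta$. Thus $|q(gh)-q(g)-q(h)|\leq4\delta$.

The homogenization $\theta(g)=\lim_m q(g^m)/m$ of this quasimorphism satisfies $|\theta-q|\leq4\delta$. Consequently $|\theta(gh)-\theta(g)-\theta(h)|\leq16\delta$, and $\theta(g^m)=m\theta(g)$ for $m\in\Z$. Clearly $|\theta|\leq l_\rho$. Applying \eqref{eq:four} to $g^mo,g^{-m}o,o,x_k$ gives
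\[d(o,g^{2m}o)\leq\max\{q(g^m),q(g^{-m})\}+d(o,g^mo)+4\delta .\]
Dividing by $m$ and letting $m\to\infty$, we conclude that $|\theta|=l_\rho$ on $\langle a,b\rangle$.

In particular $\theta$ does not vanish on primitive elements. After inverting $a$ or $b$, we have $\theta(a)>0>\theta(b)$. Put $(u_0,v_0)=(a,b)$. Let $(u_{i+1},v_{i+1})$ be $(u_iv_i,v_i)$ if $\theta(u_iv_i)>0$, and $(u_i,u_iv_i)$ otherwise. Then $\theta(u_i)>0>\theta(v_i)$ for all $i$. Both moves occur infinitely often, because $\theta(u_iv_i^m)\to-\infty$ and $\theta(u_i^mv_i)\to+\infty$ as $m\to\infty$. So the primitive elements $u_i$ and $v_i$ tend to infinity in the abelianization, and (BQb) shows that their lengths tend to infinity. However, once both lengths exceed $16\delta$,
\[l_\rho(u_iv_i)\leq|l_\rho(u_i)-l_\rho(v_i)|+16\delta\leq\max\{l_\rho(u_i),l_\rho(v_i)\}.\]
The maximum is then eventually non-increasing, a contradiction.
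\end{proof}

The second lemma follows the argument of \cite[Lemma 3.4]{Min}.

\begin{Lemma}\label{lem:tuples}
For every $R$ there are, up to simultaneous conjugation, only finitely many tuples $(c_1,\dots,c_r)$ which are part of a basis of $\F_n$ and satisfy $\max_i d(x,c_ix)\leq R$ for some $x\in\X$.
\end{Lemma}

\begin{proof}
The elements $c_i$ and $c_ic_j$, for $i\neq j$, are primitive with $l_\rho\leq2R$. By (BQb), their cyclically reduced lengths are at most some integer $M=M(\rho,R)$. If the axes of $c_i$ and $c_j$ in the Cayley tree are at distance $t>0$, then $\Vert c_ic_j\Vert=\Vert c_i\Vert+\Vert c_j\Vert+2t$. So the $M$-neighborhoods of the axes meet pairwise. Being subtrees, they have a common vertex. After a conjugation this vertex is the identity, and then $|c_i|\leq3M$ for all $i$.
\end{proof}

\section{Carriers and their shortening}\label{sec:carriers}

The aim of this section is Proposition \ref{prop:dichotomy}, which holds for an arbitrary representation $\rho$.

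\subsection{Notations}
A \emph{carrier} is a pair $(T,f)$, where $T$ is a simplicial tree with a free action of $\F_n$ and finite quotient, and $f$ is a $\rho$-equivariant map from the vertices of $T$ to $\X$. The combinatorial distance in $T$ is $d_T$. For vertices $u,v$ we write $|uv|=d(f(u),f(v))$. Gromov products of vertices, and alignment of edge paths, always refer to the images of the vertices under $f$. The \emph{length} of an edge $e=(u,v)$ is $|e|=|uv|$, which may be zero. The \emph{volume} of the carrier is the sum of the lengths of the edges of $T/\F_n$.

A \emph{subforest} is an invariant subgraph of $T$ containing all the vertices. It is \emph{$\lambda$-undistorted}, for $\lambda\geq1$, if
\[|uv|\geq d_T(u,v)/\lambda-\lambda\]
whenever $u$ and $v$ lie in the same component. We write $T\setminus \F_ne$ for the subforest obtained by deleting the orbit of an edge $e$. The edge $e$ is \emph{essential} if no component of $T\setminus\F_ne$ is invariant under $\F_n$. Equivalently, $e$ belongs to the minimal invariant subtree.

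\begin{Lemma}\label{lem:short}
Assume (BQb). For all $N$ and $R$ there is $\lambda$ with the following property. If $T/\F_n$ has at most $N$ edges, then every subforest which omits an essential edge, and whose edges have length at most $R$, is $\lambda$-undistorted.
\end{Lemma}

\begin{proof}
Let $S$ be a component of the subforest, $v$ a vertex of $S$, and $H$ the stabilizer of $S$. As $S/H$ is a subgraph of $T/\F_n$, the group $H$ is a free factor. It is proper because an essential edge is omitted. Every vertex of $S$ is within combinatorial distance $N$ of $Hv$, and a maximal tree of $S/H$ yields a basis $c_1,\dots,c_r$ of $H$ with $d_T(v,c_iv)\leq2N$. So it suffices to show that $h\mapsto hf(v)$ is a quasi-isometric embedding of $H$, with uniform constants for the word metric of this basis.

There is nothing to prove if $r=0$. Otherwise, by Lemma \ref{lem:tuples}, we may translate $S$ and $v$ so that $(c_1,\dots,c_r)$ belongs to a finite list depending only on $\rho$, $N$ and $R$. If $r=1$, we conclude with $d(f(v),c_1^mf(v))\geq|m|\,l_\rho(c_1)$. If $r\geq2$, then $f(v)$ lies in a fixed bounded set by Lemma \ref{lem:bounded}. We conclude because the finitely many groups $H$ in question are convex-cocompact.
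\end{proof}

\subsection{Subdivisions and slides}
Let $e=(u,v)$ be an oriented edge. To \emph{subdivide} $e$ is to add a vertex on $e$, send it to a point of a geodesic $[f(u),f(v)]$, and extend equivariantly. This preserves the volume, and the pieces of an essential edge are essential.

Let $p$ be an edge path from $u$ to a vertex $x$ in $T\setminus\F_ne$. To \emph{slide} $e$ along $p$ is to replace every edge $ge$ by an edge $ge^*$ from $gx$ to $gv$, keeping $f$ unchanged. This alters neither the forest $T\setminus\F_ne$ nor the tree obtained by collapsing its components. So the result is again a carrier, and $e^*$ is essential if $e$ was. The \emph{size} of the slide is the maximum of $|uy|$ over the vertices $y$ of $p$.

\begin{Lemma}\label{lem:moves}
Suppose that the axis in $T$ of an element $w\neq1$ is $\kappa$-aligned. After a subdivision, the axis of $w$ is $7\kappa$-aligned. After a slide of size $r$, it is $(\kappa+3r)$-aligned.
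\end{Lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:insert}. For the second, replace each edge $ge$ of the axis by $gp$ followed by $ge^*$, and do likewise for reversed edges. This gives a $w$-periodic path in the new tree. Its image in $\X$ is obtained from the old sequence by repeating terms and moving them by at most $r$, so it is $(\kappa+3r)$-aligned. A $w$-periodic path in a tree contains the vertices of the axis of $w$ as a subsequence.
\end{proof}

\subsection{The shortening alternative}

\begin{Proposition}\label{prop:dichotomy}
For every $\lambda\geq1$ there is $\Lambda=\Lambda(\lambda,\delta)$ with the following property. Let $Z\subset Y$ be subforests of a carrier. Suppose that $Z$ is $\lambda$-undistorted, that its edges have length at most $\lambda$, and that the other edges of $Y$, called \emph{long}, have length at least $\Lambda$. Then one of the following holds.
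\begin{itemize}
\item[(i)] The subforest $Y$ is $\lambda$-undistorted, and every reduced path in $Y$ is $\Lambda$-aligned.
\item[(ii)] The volume can be decreased by at least $2$ by at most one subdivision of an edge of $Y$, followed by one slide of size at most $\Lambda$ along a path in $Y$. The edge that slides is a long edge $e$ or a piece of it, and its final length is at least $|e|-\Lambda$.
\end{itemize}
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:morse}, reduced paths in $Z$ are $\lambda^*$-aligned. Put
\[s=2\lambda^*+2\eta+2,\qquad \mu=s+\lambda,\qquad \sigma=2\mu+\eta,\qquad r=\sigma+2\eta+2 .\]
Choose an integer $J>\lambda(\lambda+\sigma)$, and put $\nu=2r+J(\sigma+\eta)$ and $\Lambda=14\nu$. Note that $\nu\geq4\mu+6\eta+4$. We assume that (ii) fails and prove (i).

\smallskip
\emph{Step 1. If $e=(u,v)$ is long and $u'$ lies in the $Z$-component of $u$, then $(v|u')_u\leq\mu$.}

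Suppose that $(v|u')_u>\mu$, so that $|uu'|>\mu$. Let $x$ be the first vertex on the reduced path from $u$ to $u'$ with $|ux|\geq s$. Then $|ux|\leq\mu$, and $(x|u')_u\geq|ux|-\lambda^*$ by alignment. By \eqref{eq:gromov} we get $(v|x)_u\geq|ux|-\lambda^*-\eta$. Hence
\[|xv|=|uv|+|ux|-2(v|x)_u\leq|uv|-s+2\lambda^*+2\eta=|uv|-2 .\]
The slide of $e$ from $u$ to $x$ has size at most $\mu$, so (ii) holds, a contradiction.

\smallskip
\emph{Step 2. If $e=(u,v)$ and $e'=(u',v')$ are distinct oriented long edges, with $u$ and $u'$ in the same $Z$-component, then $(v|v')_u\leq\nu$.}

For any two such edges,
\begin{equation}\label{eq:close}
(v|v')_u>\mu+\eta\quad\Longrightarrow\quad|uu'|\leq\sigma .
\end{equation}
Indeed, $(v|u')_u\leq\mu$ and \eqref{eq:gromov} then force $(v'|u')_u\leq\mu+\eta$, while $(v'|u)_{u'}\leq\mu$ by Step 1. These last two products add up to $|uu'|$. Now suppose that $(v|v')_u>\nu$, so that $|uu'|\leq\sigma$. There are two cases.

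Assume first that $e'=ge$ as oriented edges. Then $g\neq1$, and $g$ preserves the $Z$-component of $u$. For $0\leq i<J$ we have $d(f(u),g^if(u))\leq J\sigma$, and so $(g^iv|g^{i+1}v)_u>\nu-J\sigma$. Repeated use of \eqref{eq:gromov} gives
\[(v|g^Jv)_u>\nu-J(\sigma+\eta)=2r>\mu+\eta.\]
By \eqref{eq:close}, applied to $e$ and $g^Je$, we get $d(f(u),g^Jf(u))\leq\sigma$. But $d_T(u,g^Ju)\geq J$ and $Z$ is $\lambda$-undistorted, which contradicts the choice of $J$.

Assume next that $e'$ is not a translate of the oriented edge $e$. Subdivide $e$ at a vertex $y$ with $|uy|=r$. If $e'$ is a translate of the reverse of $e$, it is thereby subdivided at distance $r$ from $v'$. In either case let $e''=(u',v'')$ be the piece of $e'$ that starts at $u'$, so that $|v'v''|\leq r$. The reduced path from $u'$ to $u$ in $Z$, followed by the edge $(u,y)$, crosses no translate of $e''$. Slide $e''$ along this path. The size of the slide is at most $\max\{\sigma+2\lambda^*,\sigma+r\}=\sigma+r$. Since $(y|v)_u=r$ and $(v|v'')_u>\nu-r\geq r$, inequality \eqref{eq:gromov} gives $(y|v'')_u\geq r-\eta$. Therefore
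\[|yv''|\leq|uv''|-r+2\eta\leq|u'v''|+\sigma-r+2\eta=|e''|-2 .\]
Also $|yv''|\geq|e'|-\sigma-2r$. So (ii) holds, again a contradiction.

\smallskip
\emph{Step 3. Conclusion.}

Paths in $Z$ already satisfy the required estimates. Consider a reduced path in $Y$ from $x_0$ to $x_{k+1}$ whose long edges are, in order, $(x_1,y_1),\dots,(x_k,y_k)$, with $k\geq1$. Let $1\leq i\leq k$. Step 1 gives $(x_i|x_{i+1})_{y_i}\leq\mu$, and so
\begin{equation}\label{eq:step}
(y_i|x_{i+1})_{x_i}\geq\Lambda-\mu,\qquad|x_ix_{i+1}|\geq\Lambda+|y_ix_{i+1}|-2\mu .
\end{equation}
Moreover $(x_{i-1}|y_i)_{x_i}\leq\nu$. For $i=1$ this follows from Step 1, and for $i\geq2$ from Step 2 applied to $(x_i,y_i)$ and $(y_{i-1},x_{i-1})$. By \eqref{eq:gromov} we obtain $(x_{i-1}|x_{i+1})_{x_i}\leq\nu+\eta$. Lemma \ref{lem:chain} now shows that $x_0,\dots,x_{k+1}$ is $2\nu$-aligned.

By Lemma \ref{lem:insert}, each subpath from $x_i$ to $x_{i+1}$ is $7\mu$-aligned, and $7\mu\leq2\nu$. By the same lemma the whole path is $\Lambda$-aligned. Finally, the excess of $x_0,\dots,x_{k+1}$ is at most $4k\nu$, so \eqref{eq:step} gives
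\[|x_0x_{k+1}|\geq|x_0x_1|+\sum_{i=1}^k\big(|y_ix_{i+1}|+\Lambda-2\mu-4\nu\big)\geq d_T(x_0,x_{k+1})/\lambda-\lambda .\]
The last inequality holds because $Z$ is $\lambda$-undistorted and $\Lambda-2\mu-4\nu\geq\lambda+1$.
\end{proof}

\section{Gates and proof of the main equivalences of Theorem \ref{thm:main}}\label{sec:gates}

\subsection{Carriers adapted to a primitive element}
A \emph{gate} of a carrier $(T,f)$ is an essential edge $e_0$ of length zero. Each translate of $e_0$ is sent to a single point of $\X$. For a primitive element $w$, the translates of $e_0$ crossed by the axis of $w$ thus define a sequence $(z_i)$ in $\X$, which is empty or bi-infinite. We call it the \emph{gate sequence} of $w$.

\begin{Definition}
The triple $(T,f,e_0)$ is \emph{adapted to $w$} if the gate sequence of $w$ satisfies, for all $i$,
\[(z_{i-1}|z_{i+1})_{z_i}\leq2\eta\qquad\text{and}\qquad d(z_i,z_{i+1})\geq8\eta+1 .\]
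\end{Definition}

\begin{Remark}\label{rem:adapted}
\begin{enumerate}
\item Adapted carriers exist. Take the Cayley tree of a basis containing $w$, with any equivariant map, and create a gate by subdividing an edge labeled by another member of the basis. The gate sequence is then empty.
\item The gates crossed by $w$ are the edges of its axis in the tree obtained by collapsing the components of $T\setminus\F_ne_0$, and there are none if $w$ is elliptic in that tree. Subdivisions and slides performed inside $T\setminus\F_ne_0$ change neither this tree nor the images of the gates. So they turn adapted carriers into adapted carriers.
\end{enumerate}
\end{Remark}

The next two lemmas pass from a gate to the whole axis, and back.

\begin{Lemma}\label{lem:gate-axis}
Let $(T,f,e_0)$ be adapted to $w$. Suppose that $Y=T\setminus\F_ne_0$ is $\lambda$-undistorted and that its reduced paths are $\lambda$-aligned. Then there is $\kappa=\kappa(\lambda,\delta)$ such that the axis of $w$ is $\kappa$-aligned and any two of its vertices satisfy
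\begin{equation}\label{eq:axis}
|uv|\geq d_T(u,v)/\kappa-\kappa .
\end{equation}
\end{Lemma}

\begin{proof}
This is clear if the gate sequence is empty. Otherwise it is $4\eta$-aligned by Lemma \ref{lem:chain}, and the bound on the excess gives $d(z_i,z_j)\geq|i-j|$. By Lemma \ref{lem:insert}, the axis is $\kappa_0$-aligned with $\kappa_0=7\max\{\lambda,4\eta\}$.

Choose an integer $N$ with $N/\lambda-\lambda\geq6\kappa_0+1$. A segment of the axis with at least $(N+1)^2$ edges either crosses more than $N$ gates or contains $N$ consecutive edges of $Y$. In both cases it contains two vertices whose images are at least $6\kappa_0+1$ apart. By alignment, the images of its endpoints are at least $2\kappa_0+1$ apart. Now put $k=\lfloor d_T(u,v)/(N+1)^2\rfloor$. If $k\geq1$, cut the segment from $u$ to $v$ into $k$ segments of this kind. The bound on the excess gives $|uv|\geq k$.
\end{proof}

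\begin{Lemma}\label{lem:axis-gate}
Suppose that the axis of $w$ in a carrier is $\kappa$-aligned, and that some essential edge $e$ has length $L\geq4\kappa+8\eta+1$. Then there is a carrier adapted to $w$ with the same volume.
\end{Lemma}

\begin{proof}
Subdivide $e$ twice, sending both new vertices to the midpoint of a geodesic between the images of its endpoints. The middle edge is a gate. Let $x_i,y_i\in\X$ be the images of the endpoints of the successive translates of $e$ crossed by the axis, in the order in which they are met. The gate sequence consists of the corresponding midpoints $z_i$.

Put $t_i=d(y_i,x_{i+1})$. By alignment, $d(x_i,y_{i+1})\geq2L+t_i-4\kappa$. Hence
\[d(z_i,z_{i+1})\geq L+t_i-4\kappa\geq8\eta+1 .\]
As $d(y_i,z_{i+1})\leq t_i+L/2$, we also get $(y_i|z_{i+1})_{z_i}\geq L/2-2\kappa>2\eta$. Symmetrically, $(x_i|z_{i-1})_{z_i}>2\eta$. Two applications of \eqref{eq:gromov} give
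\[0=(x_i|y_i)_{z_i}\geq\min\{(x_i|z_{i-1})_{z_i},\,(z_{i-1}|z_{i+1})_{z_i},\,(z_{i+1}|y_i)_{z_i}\}-2\eta ,\]
so $(z_{i-1}|z_{i+1})_{z_i}\leq2\eta$.
\end{proof}

\subsection{The equivalence of (BQb), (BQd) and (PS)}

\begin{Proposition}\label{prop:easy}
Condition (PS) implies (BQd), and (BQd) implies (BQb).
\end{Proposition}

\begin{proof}
If $w$ is primitive and cyclically reduced, then \eqref{eq:PS} applied to $1$ and $w^m$ gives $l_\rho(w)\geq\Vert w\Vert/C$.

Assume (BQd). The finiteness in (BQb) is immediate. Let $H$ be a proper free factor. Since (BQd) does not depend on the basis, we may assume that $H$ is generated by part of the basis. Let $t$ be a member of the basis outside $H$. For $h\in H$, the word $ht$ is primitive and cyclically reduced, so
\[d(o,ho)+d(o,to)\geq l_\rho(ht)\geq|h|/C-D .\]
Hence $\rho$ is convex-cocompact on $H$.
\end{proof}

\begin{Theorem}\label{thm:hard}
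Condition (BQb) implies (PS).
\end{Theorem}

\begin{proof}
Suppose that $\rho$ satisfies (BQb) and is not primitive-stable. For each $k$, choose a primitive element $w_k$ on whose axis \eqref{eq:PS} fails with $C=k$. Let $V_k$ be the infimum of the volumes of the carriers adapted to $w_k$, and let $(T_k,f_k,e_k)$ be one of volume less than $V_k+1$.

Pass to the minimal invariant subtree, and erase the vertices of valence two other than the endpoints of the translates of the gate. This does not increase the volume or change the gate sequence. All edges are now essential, and $T_k/\F_n$ has at most $3n-1$ edges. Number these edges. After passing to a subsequence, their number is constant, and the length of each one either stays bounded or tends to infinity with $k$. Let $Z_k$ be the subforest formed by the edges of the first kind, which include the gate. Let $Y_k=T_k\setminus\F_ne_k$. From now on $k$ is large, and constants do not depend on $k$.

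\smallskip
\emph{Step 1. There is $\kappa$ such that the axis of $w_k$ in $T_k$ is $\kappa$-aligned and satisfies \eqref{eq:axis}.}

The subforest $Z_k\cap Y_k$ omits the gate, so it is uniformly undistorted by Lemma \ref{lem:short}. Apply Proposition \ref{prop:dichotomy} to $Z_k\cap Y_k\subset Y_k$. By Remark \ref{rem:adapted}(2), alternative (ii) would produce an adapted carrier of volume less than $V_k-1$. So (i) holds, and Lemma \ref{lem:gate-axis} applies.

\smallskip
\emph{Step 2. We have $Z_k=T_k$.}

Otherwise $Z_k$ omits an essential edge, and it is uniformly undistorted by Lemma \ref{lem:short}. Apply Proposition \ref{prop:dichotomy} to $Z_k\subset T_k$. If (i) holds for some $k$, then $f_k$ is a quasi-isometric embedding. Then $\rho$ is convex-cocompact, hence primitive-stable, contrary to our assumption.

So (ii) holds, and it produces carriers of volume less than $V_k-1$. In these carriers the axes of the $w_k$ are uniformly aligned, by Step 1 and Lemma \ref{lem:moves}. The edge that has been slid is essential, and its length tends to infinity. By Lemma \ref{lem:axis-gate}, there is a carrier adapted to $w_k$ of volume less than $V_k-1$. This contradicts the definition of $V_k$.

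\smallskip
\emph{Step 3. Conclusion.}

By Step 2, all edge lengths are uniformly bounded. A vertex $v_k$ of $T_k$ and a maximal tree of $T_k/\F_n$ determine a basis of $\F_n$ whose members move $v_k$ by at most $6n$ in $T_k$. By Lemma \ref{lem:tuples}, after translating $v_k$ and passing to a subsequence, this basis does not depend on $k$. By Lemma \ref{lem:bounded}, the points $f_k(v_k)$ stay at bounded distance from $o$.

Collapsing the lifts of the maximal tree turns $T_k$ into the Cayley tree of this fixed basis. So the maps $g\mapsto gv_k$ from $\F_n$ to $T_k$ are equivariant quasi-isometries with uniform constants. By stability of quasi-geodesics, they send the axis of $w_k$ in the original Cayley tree into a uniform neighborhood of its axis in $T_k$. Inequality \eqref{eq:axis} then yields \eqref{eq:PS} on the axis of $w_k$, with a constant independent of $k$. This contradicts the choice of $w_k$.
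\end{proof}

\section{Lengths of products and the threshold in rank two}\label{sec:two}

In this section we prove that (BQa) implies (BQb) when $n=2$. The converse is obvious, so this completes the proof of Theorem \ref{thm:main}. We put $\Delta=4\delta$.

\subsection{Coordinates associated with a hyperbolic isometry}
A \emph{weighted sequence} is a sequence $p=(p_i,s_i)$ in $\X\times\R$ such that $d(o,p_i)-s_i$ is bounded above. A point of $\X$ is regarded as a constant sequence of weight zero. For $p=(p_i,s_i)$ and $q=(q_j,t_j)$, put
\[\pair pq=\limsup_{i,j\to\infty}\big(d(p_i,q_j)-s_i-t_j\big)\in[-\infty,\infty).\]
This pairing is symmetric, is invariant under isometries, and extends $d$. Taking upper limits in \eqref{eq:four} over four independent indices gives
\begin{equation}\label{eq:ptolemy}
\pair pq+\pair{p'}{q'}\leq\max\{\pair p{p'}+\pair q{q'},\ \pair p{q'}+\pair q{p'}\}+\Delta .
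\end{equation}

Let $A$ be a hyperbolic isometry. The sequence $(A^io)_{i\in\Z}$ is $\lambda$-aligned for some $\lambda$, by Lemma \ref{lem:morse}. Thus $d(o,A^{ij}o)\geq j\,(d(o,A^io)-2\lambda)$ for $i,j\geq1$, and so $0\leq d(o,A^io)-i\,l_S(A)\leq2\lambda$. Hence $A_\pm=(A^{\pm i}o,\,i\,l_S(A))$ are weighted sequences, and the numbers $\pair{A_+}{A_-}$ and $\pair x{A_\pm}$, for $x\in\X$, are finite. Define
\[\alpha_\pm(p)=\pair p{A_\mp}-\pair{A_+}{A_-}.\]
On $\X$ these functions are $1$-Lipschitz and satisfy $\alpha_\pm(Ax)=\alpha_\pm(x)\pm l_S(A)$. They play the role of logarithmic coordinates in an eigenbasis. By \eqref{eq:ptolemy}, for $x\in\X$ and any weighted sequence $q$, each of the three numbers
\begin{equation}\label{eq:three}
\pair xq,\qquad\alpha_+(x)+\pair{A_+}q,\qquad\alpha_-(x)+\pair{A_-}q
\end{equation}
is at most $\Delta$ plus the maximum of the other two. These properties persist if a constant is added to the weights of $A_+$ or of $A_-$.

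\subsection{Two estimates on products}

\begin{Proposition}\label{prop:product}
If $A$ and $B$ are isometries with $l_S(A)>6\delta$ and $l_S(B)>6\delta$, then
\[\max\{l_S(AB),l_S(AB^{-1})\}\geq l_S(A)+l_S(B)-12\delta .\]
\end{Proposition}

\begin{proof}
Replacing $B$ by $B^{-1}$ if needed, assume that
\[\pair{A_+}{B_-}+\pair{A_-}{B_+}\geq\pair{A_+}{B_+}+\pair{A_-}{B_-}.\]
By \eqref{eq:ptolemy}, the left side is at least $\pair{A_+}{A_-}+\pair{B_+}{B_-}-\Delta$, so it is finite. Add constants to the weights so that both of its terms vanish. We can still add opposite constants to the weights of $A_+$ and $B_-$, which shifts the two terms on the right in opposite directions. We may therefore assume that
\[\pair{A_+}{B_-}=\pair{A_-}{B_+}=0,\qquad\pair{A_+}{B_+}\leq0,\qquad\pair{A_-}{B_-}\leq0 .\]
These conditions are symmetric in $A$ and $B$, and they give $\pair{A_+}{A_-}+\pair{B_+}{B_-}\leq\Delta$.

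Let $\beta_\pm$ be the coordinates associated with $B$. Consider the subsets $U_A=\{\alpha_+-\alpha_->\Delta\}$ and $U_B=\{\beta_+-\beta_->\Delta\}$ of $\X$. For $x\in U_A$, taking $q=B_-$ and then $q=B_+$ in \eqref{eq:three} gives
\[\pair x{B_-}\geq\alpha_+(x)-\Delta,\qquad\pair x{B_+}\leq\alpha_+(x)+\Delta .\]
It follows that $\beta_+(Bx)-\beta_-(Bx)\geq2l_S(B)-2\Delta>\Delta$. So $Bx\in U_B$, and moreover
\[\beta_+(Bx)\geq\alpha_+(x)+l_S(B)-\Delta-\pair{B_+}{B_-}.\]
The same holds with $A$ and $B$ exchanged. Hence $AB$ maps $U_A$ into itself, and on $U_A$ it increases $\alpha_+$ by at least $l_S(A)+l_S(B)-3\Delta$. The set $U_A$ contains $A^ko$ for large $k$, and $\alpha_+$ is $1$-Lipschitz. Iterating $AB$ gives the result.
\end{proof}

\begin{Proposition}\label{prop:twist}
Let $A$ be a hyperbolic isometry and $B$ any isometry. Then either $l_S(A^kB)\to\infty$ as $k\to+\infty$, or $l_S(A^kB)\leq6\delta$ for all large $k$.
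\end{Proposition}

\begin{proof}
Put $\ell=l_S(A)$ and $M_{\tau\sigma}=\alpha_\tau(BA_\sigma)$ for $\tau,\sigma\in\{+,-\}$. By \eqref{eq:three} with $q=B^{-1}A_{-\tau}$, each of the numbers
\begin{equation}\label{eq:matrix}
\alpha_\tau(Bx),\qquad M_{\tau+}+\alpha_+(x),\qquad M_{\tau-}+\alpha_-(x)
\end{equation}
is at most $\Delta$ plus the maximum of the other two.

Suppose that $M_{++}>-\infty$. Choose $s\geq0$ with $M_{++}+s>M_{+-}+\Delta$. On the nonempty set $U=\{\alpha_+-\alpha_-\geq s\}$, property \eqref{eq:matrix} gives
\[\alpha_+(Bx)\geq\alpha_+(x)+M_{++}-\Delta,\qquad\alpha_-(Bx)\leq\alpha_+(x)+\max\{M_{-+},M_{--}\}+\Delta .\]
So for large $k$ the isometry $A^kB$ maps $U$ into itself, and on $U$ it increases $\alpha_+$ by at least $k\ell+M_{++}-\Delta$. Thus $l_S(A^kB)\to\infty$.

Suppose that $M_{++}=-\infty$. Applying \eqref{eq:ptolemy} to $BA_-,A_-,BA_+,A_+$ gives $M_{+-}+M_{-+}\leq\Delta$. Fix $k$ with $k\ell\geq M_{--}$, and choose $c\in\R$ such that
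\[M_{+-}+k\ell-c\leq\Delta/2\qquad\text{and}\qquad M_{-+}-k\ell+c\leq\Delta/2 .\]
By \eqref{eq:matrix}, the function $h=\max\{\alpha_+,\alpha_-+c\}$ satisfies $h(A^kBx)\leq h(x)+3\Delta/2$ for all $x\in\X$. By \eqref{eq:three} with $q=o$, the difference $d(x,o)-h(x)$ is bounded above. Hence $l_S(A^kB)\leq3\Delta/2=6\delta$.
\end{proof}

\subsection{The Farey tree}
Let $\F_2=\langle a,b\rangle$. Consider the two rooted binary trees of bases with roots $(a,b)$ and $(a,b^{-1})$, in which the children of $(u,v)$ are $(uv,v)$ and $(u,uv)$. Label the node $(u,v)$ by $[uv]$. It is classical that each class of $\PP(\F_2)$ other than $[a]$ and $[b]$ labels exactly one node; see \cite[\S6.2]{Sch25}. If $(u',v')$ is a child of $(u,v)$, then $l_\rho(u'v'^{-1})$ is the length of the entry of $(u,v)$ that was replaced.

\begin{Proposition}
For $n=2$, condition (BQa) implies (BQb).
\end{Proposition}

\begin{proof}
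Let $K$ be given by (BQa), and put $\varepsilon=K-12\delta>0$. Call a node $(u,v)$ \emph{expanding} if
\[l_\rho(u)>K,\qquad l_\rho(v)>K,\qquad l_\rho(uv)\geq l_\rho(u)+l_\rho(v)-12\delta.\]
In that case $l_\rho(uv)\geq\max\{l_\rho(u),l_\rho(v)\}+\varepsilon$. Each child $(u',v')$ then satisfies $l_\rho(u'v'^{-1})<l_\rho(u')+l_\rho(v')-12\delta$, so it is expanding by Proposition \ref{prop:product}. Consequently all the labels at or below an expanding node $(u,v)$ have length greater than $\max\{l_\rho(u),l_\rho(v)\}$.

Suppose that infinitely many primitive classes have length at most $M$. By K\"onig's lemma there is an infinite branch $(u_i,v_i)$ such that infinitely many of these classes occur below each of its nodes.

Assume first that both entries change infinitely often along the branch. By (BQa), both have length greater than $K$ for large $i$. If some node of the branch is expanding, then $l_\rho(u_i)+l_\rho(v_i)$ increases by at least $\varepsilon$ at each later step. Eventually all the labels below $(u_i,v_i)$ are longer than $M$, a contradiction. So no node of the branch is expanding. For large $i$, Proposition \ref{prop:product} then gives
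\[l_\rho(u_{i+1}v_{i+1}^{-1})\geq l_\rho(u_{i+1})+l_\rho(v_{i+1})-12\delta .\]
So the replaced entry is longer than the new one by at least $\varepsilon$. The positive quantity $l_\rho(u_i)+l_\rho(v_i)$ thus decreases by at least $\varepsilon$ at every step, which is impossible.

Assume now that the branch ends with the nodes $(u,u^kv)$, $k\geq0$. The case $(uv^k,v)$ is symmetric. By (BQa) and Proposition \ref{prop:twist}, we have $l_\rho(u^kv)\to\infty$. The child of $(u,u^kv)$ off the branch is $(u',v')=(u^{k+1}v,u^kv)$, and $u'v'^{-1}=u$. For large $k$ it is therefore expanding, by Proposition \ref{prop:product}, and its entries are longer than $M$. So for large $k$ all the labels below $(u,u^kv)$ are longer than $M$, again a contradiction.
\end{proof}

\section{Absence of a threshold in higher rank}\label{sec:example}

We now prove Theorem \ref{thm:nothreshold}. Write $\F_n=H*\langle t\rangle$, where $H=\langle a_1,\dots,a_m\rangle$ and $m=n-1\geq2$. Put
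\[\gamma=a_1^2\cdots a_m^2,\qquad\omega=a_1^3\cdots a_m^3 .\]

\subsection{Forbidden subwords}
The \emph{Whitehead graph} of a cyclically reduced word has the letters and their inverses as vertices, and an edge from $x^{-1}$ to $y$ for each cyclic subword $xy$. If the word is conjugate into a proper free factor, then this graph is disconnected or has a cut vertex \cite{Sta}. As in \cite[\S4]{Min}, we use this to exclude certain subwords.

\begin{Lemma}\label{lem:block}
A cyclically reduced word that is conjugate into a proper free factor has no cyclic subword $tc^jt^{-1}$ or $t^{-1}c^jt$ with $c\in\{\gamma,\omega\}$ and $j\neq0$.
\end{Lemma}

\begin{proof}
By the symmetry $t\mapsto t^{-1}$, it suffices to treat $tc^jt^{-1}$. Let $w$ be a shortest counterexample. Its Whitehead graph contains the cycle $t^{-1},a_1,a_1^{-1},\dots,a_m,a_m^{-1},t^{-1}$, which visits every vertex except $t$. If $t$ had two distinct neighbors, the graph would be connected without a cut vertex. So there is a letter $x$ such that every $t$ in the cyclic word $w$ is preceded by $x$, and every $t^{-1}$ is followed by $x^{-1}$. As $w$ is reduced and is not a power of $t$, we have $x\neq t^{\pm1}$.

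The automorphism that fixes $H$ and sends $t$ to $x^{-1}t$ erases these occurrences of $x^{\pm1}$. No letter $t^{\pm1}$ cancels, because a subword $t^{-1}ht$ with $h\in H\setminus\{1\}$ becomes $t^{-1}(xhx^{-1})t$, while subwords $tht^{-1}$ are preserved. We obtain a shorter counterexample, a contradiction.
\end{proof}

\subsection{Construction of the space}
Identify $H$ with the fundamental group of a once-punctured non-orientable surface of genus $m$, with $\gamma$ going around the puncture. Fix a finite-area hyperbolic metric on it. The element $\omega$ is neither peripheral nor a proper power. So it is represented by a closed geodesic, parametrized by $\R/L\Z$, with finitely many self-intersections. Let $S\subset\R/L\Z$ be the finite set of their parameters. If $p$ is a large prime, no two distinct elements of $S$ differ by a multiple of $L/p$.

Fix a smooth positive function $\phi$ on $(-\infty,1]$ such that $\phi(r)=e^{-r}$ for $r\leq0$, $\phi''\geq\phi$, and $\phi'(1)=0$. Define $R$ by $e^{-R}\phi(1)=L/p$. In the cusp, replace the metric $dr^2+e^{-2r}d\vartheta^2$, where $\vartheta\in\R/\Z$, by $dr^2+e^{-2R}\phi(r-R)^2d\vartheta^2$, and cut the cusp at $r=R+1$. This gives a compact surface of curvature at most $-1$, with geodesic boundary of length $L/p$.

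Its universal cover $P$ is $\mathrm{CAT}(-1)$. Let $\ell_\gamma,\ell_\omega:\R\to P$ be the axes of $\gamma$ and $\omega$, parametrized by arc length in the direction of translation. We call their translates \emph{$\gamma$-lines} and \emph{$\omega$-lines}. Since $R\to\infty$ as $p\to\infty$, we can choose $p$ so that every $\gamma$-line of $P$ is at distance at least $K+1$ from all other lines of both types. Let
\[\Gamma=\langle H,t\mid t\gamma^pt^{-1}=\omega\rangle .\]
Take one copy $gP$ of $P$ for each vertex $gH$ of the Bass-Serre tree of this HNN extension. Let $\X$ be the result of identifying $g\,\ell_\omega(s)$ with $gt\,\ell_\gamma(s)$, for all $g\in\Gamma$ and $s\in\R$. There is one such gluing of lines for each edge of the tree.

\begin{Lemma}\label{lem:space}
The space $\X$ is a proper $\mathrm{CAT}(-1)$ space in which the copies of $P$ are convex. The action of $\Gamma$ on $\X$ is proper and cocompact.
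\end{Lemma}

\begin{proof}
The curvature bound and the convexity follow from the gluing theorem \cite[II.11.1]{BH}, applied inductively to finite subtrees. Each $\omega$-line is glued to one $\gamma$-line. Each $\gamma$-line is glued to $p$ different $\omega$-lines, with parameters shifted by the $p$ multiples of $L/p$ in $\R/L\Z$. By the choice of $p$, at most one of the $p$ points glued to a given point of a $\gamma$-line is a crossing point of $\omega$-lines. Hence each identification class contains at most one crossing point, and it is finite.

Give $P$ an $H$-invariant cell structure with finite quotient, in which the lines are subcomplexes whose vertices have parameters in $(S\cup\{0\})+(L/p)\Z$. The gluings are cellular. So $\X$ is a locally finite complex with finitely many orbits of cells. Cell stabilizers are finite, because $\Gamma$ acts freely on the disjoint union of the copies of $P$.
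\end{proof}

\subsection{Properties of the representation}
We use two known results. The first is the Freiheitssatz \cite[Chapter IV.5]{LS}: in a one-relator group with cyclically reduced relator, a subset of the generators omitting a letter that occurs in the relator freely generates a free subgroup. The second is a case of \cite[Theorem D]{BW}: if a hyperbolic group is built from trivial groups by finitely many amalgamations and HNN extensions over cyclic (possibly trivial) subgroups, then all its finitely generated subgroups are quasiconvex.

\begin{proof}[Proof of Theorem \ref{thm:nothreshold}]
Let $\rho$ be the composition $\F_n\to\Gamma\to\Isom(\X)$.

By Lemma \ref{lem:block}, the relator $t\gamma^pt^{-1}\omega^{-1}$ is not conjugate into any proper free factor. The Freiheitssatz, applied in a basis extending a basis of the factor, shows that every proper free factor injects into $\Gamma$. By Lemma \ref{lem:space}, the group $\Gamma$ is hyperbolic and its orbit map is a quasi-isometry. Its finitely generated subgroups are quasiconvex by \cite{BW}. So $\rho$ is convex-cocompact on every proper free factor.

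In particular, only finitely many classes with $l_\rho\leq K$ meet $H$. Let $w$ be primitive and not conjugate into $H$. Up to conjugation and inversion, it is a cyclically reduced word $t^{\epsilon_1}h_1\cdots t^{\epsilon_k}h_k$, with $h_i\in H$, $\epsilon_i=\pm1$ and $\epsilon_1=1$. We read indices modulo $k$. By Lemma \ref{lem:block}, this word is also cyclically reduced in the HNN extension $\Gamma$. So $w$ translates a line of the Bass-Serre tree, which passes through $H$, $tH$ and $th_1t^{\epsilon_2}H$. This line enters the copy $tP$ through $t\ell_\gamma$. It leaves through $th_1\ell_\omega$ if $\epsilon_2=1$, and through $th_1\ell_\gamma$ if $\epsilon_2=-1$. In the second case $h_1\notin\langle\gamma\rangle$, again by Lemma \ref{lem:block}. In both cases the entry and exit lines are at least $K+1$ apart. For $x\in P$, a geodesic from $x$ to $w^Nx$ meets, in order, the gluing lines of all the edges between $H$ and $w^NH$. Its length is therefore at least $N(K+1)$, and so $l_\rho(w)>K$.

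Finally, the elements $\omega^{-j}t\gamma^{pj}$, for $j\in\Z$, are primitive. They define distinct classes in $\PP(\F_n)$, as their abelianizations show, and they all have image $\rho(t)$. So (BQb) fails, and $\rho$ is not primitive-stable by Proposition \ref{prop:easy}.
\end{proof}

\section{Dynamics of $\Out(\F_n)$ at the boundary of the primitive-stable set}\label{sec:dyn}

Here $\X$ is real hyperbolic $3$-space. We combine Theorem \ref{thm:main} with a standard use of Harnack's inequality for holomorphic families of loxodromic elements.

\begin{Proposition}\label{prop:harnack}
Let $U\subset\Hom(\F_n,\PSL)$ be a connected open set in which no representation sends a primitive element to an elliptic element of finite order. If one representation in $U$ is primitive-stable, then they all are.
\end{Proposition}

\begin{proof}
For a primitive element $w$, the holomorphic function $\rho\mapsto\mathrm{Tr}^2\rho(w)$ on the connected manifold $\Hom(\F_n,\PSL)$ is nonconstant, hence open. On $U$ it omits a dense subset of $[0,4]$, so it omits all of $[0,4]$. Thus $\rho(w)$ is loxodromic throughout $U$, and $l_\rho(w)$ is the logarithm of the modulus of its larger multiplier. This is a positive pluriharmonic function of $\rho\in U$.

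Given $\rho,\rho'\in U$, Harnack's inequality along a chain of coordinate balls gives $c>0$ such that $l_{\rho'}(w)\geq c\,l_\rho(w)$ for all primitive $w$. So (BQd) passes from $\rho$ to $\rho'$, and Theorem \ref{thm:main} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
Primitive stability is an open condition \cite[Lemma 3.2]{Min}, so $\rho$ is not primitive-stable. By Proposition \ref{prop:harnack}, every connected open neighborhood of $\rho$ contains a representation $\rho'$ that sends some primitive element $w$ to an elliptic element of finite order $q$. Complete $w$ to a basis $(w,b_2,\dots,b_n)$. The automorphism that sends $b_2$ to $b_2w^q$ and fixes the other members has infinite order in $\Out(\F_n)$, and it fixes $\rho'$. So every neighborhood of $[\rho]$ contains a point with infinite stabilizer.
\end{proof}

\end{document}
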